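\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\title{Pseudo-Anosov mapping classes and\\ quantized moduli of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Quantizing the moduli space of flat connections on a surface with marked points gives projective representations of the mapping class group, one for each level and each colouring of the points. Andersen, Masbaum and Ueno conjectured that a mapping class has infinite order in these representations at all large levels exactly when it has a pseudo-Anosov piece. We prove this conjecture for the sphere with any number of marked points and for every compact simple simply connected gauge group. In genus $g\geq3$ with a marked point we prove it, at all large prime levels, for every class whose action on homology has an eigenvalue off the unit circle. For generic classes on a closed surface we prove it at most prime levels.
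\end{abstract}

\section{Introduction}

The moduli space of flat connections on a surface is a Poisson variety on which the mapping class group acts. Fock and Rosly \cite{FR} described its Poisson structure by means of graph connections and an $r$-matrix, with quantization in view. The quantized algebras \cite{AGS,BR} act on the spaces of conformal blocks. The mapping class group acts projectively on the same spaces \cite{AS}, by the quantum representations of Chern--Simons theory \cite{Wit,RT}.

How much of the classical dynamics survives quantization? The family of quantum representations is asymptotically faithful \cite{An,FWW}, yet every Dehn twist has finite order in each of them. Andersen, Masbaum and Ueno \cite{AMU} proposed that pseudo-Anosov behaviour is exactly what produces infinite order. In the formulation of ref.~\cite{DK}, their conjecture is the following.

\begin{quote}
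{\em A mapping class of a hyperbolic surface has a pseudo-Anosov piece if and only if, at every sufficiently large level, it has infinite order in the quantum representation attached to some colouring of the marked points.}
\end{quote}

The main result of this paper, Theorem \ref{main}, is that {\em the conjecture holds for every sphere with marked points}. It holds for every compact simple simply connected gauge group, and the colouring can be chosen independent of the level.

In section \ref{qr} we reduce the problem to showing that the eigenvalues of a pseudo-Anosov braid cannot all be powers of the parameter $q$. In section \ref{lk} we show that if they all are, then, for a suitable choice of the point at infinity, one strand has linking number zero with all the others. In section \ref{fn} we replace this strand by $M$ parallel copies and find that the Lawrence--Krammer matrix of the resulting braid satisfies an equation independent of $M$. This bounds the winding of iterated arcs around the strand, and no pseudo-Anosov map admits such a bound. The Appendix treats genus $g\geq3$ at prime levels by a separate, arithmetic argument.

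To our knowledge the full conjecture was known only for the sphere with four points \cite{AMU} and the torus with one point \cite{San1}. On other spheres it was known for classes detected by the homology of branched covers \cite{EJ,San2}. Further families came from point-pushing maps \cite{KS,MS} and from the growth of Turaev--Viro invariants \cite{DK,BDKY}. Recently Detcherry \cite{Det} treated the derived subgroup of the Johnson kernel at prime levels.

Several ideas below are borrowed. Moving a root of unity by a Galois automorphism to a place where the spectral radius exceeds one is the method of refs.~\cite{AMU,EJ}. The absence of cancellation in the extreme terms of the Lawrence--Krammer representation is due to Bigelow \cite{Big}, and was used by Ito and Wiest \cite{IW} to compute Garside lengths. Playing Kronecker's theorem against the Newton polytope of a pseudo-Anosov map is a theme of the work of Hadari \cite{Had} and Liu \cite{Liu} on the homology of finite covers. The Appendix rests on the character formula of Gilmer and Masbaum \cite{GM1,GM2}.

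We do not prove the conjecture for all classes in positive genus, or for a colouring prescribed in advance. We also do not address the further question, raised in ref.~\cite{AMU}, of recovering the stretch factor.

\section{Quantum representations and monomial classes}\label{qr}

Let $S$ be the sphere with marked points $p_0,\ldots,p_k$. A mapping class is {\em pure} if it fixes each marked point. Every class has a pure power, and questions about finite order will always refer to such a power. If we put $p_0$ at infinity, a pure class is represented by a pure braid $\beta$ on $k$ strands, unique up to a power of the full twist. We denote by $l_{ij}$ the linking number of the strands $i$ and $j$.

Let $V_n$ be the simple $U_q(\mathfrak{sl}_2)$-module of dimension $n+1$. Given {\em colours} $n_1,\ldots,n_k$, the $R$-matrix defines an action $\rho$ of the pure braid group on
\begin{equation}\label{dec}
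V_{n_1}\otimes\cdots\otimes V_{n_k}=\bigoplus_{n_0}V_{n_0}\otimes W(n_0,\ldots,n_k).
\end{equation}
In the standard basis of the left-hand side, the matrices $\rho(\beta)$ have entries in $\mathbb Z[q^{\pm1}]$. They preserve the weight spaces and act on the multiplicity spaces $W$. We say that the weight $\sum_{i\geq1} n_i-2m$ has {\em depth} $m$.

If $q$ is a root of unity whose order is large compared with the colours, eq.(\ref{dec}) remains valid and $W$ is the space of conformal blocks of $S$. The value $q=e^{\pi i/r}$ gives the quantum $SU(2)$ representation at level $r-2$. For even colours one also obtains the $SO(3)$ representations in this way.

We shall use the following standard properties (see, e.g., ref.~\cite{BK}).
\begin{itemize}
\item[(a)] Up to conjugation and multiplication by a power of $q$, the operator on $W$ depends only on the mapping class. It does not depend on the braid chosen, or on which marked point is put at infinity.
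\item[(b)] Giving a point the colour $0$ amounts to erasing it.
\item[(c)] Replacing a strand by $M$ parallel, mutually unlinked copies of colour $n$ amounts to colouring it by $V_n^{\otimes M}$.
\item[(d)] With $q=e^h$ and $\Omega=H\otimes H+2E\otimes F+2F\otimes E$, one has
\begin{equation}\label{first}
\rho(\beta)=1+hX+O(h^2),\qquad X=\sum_{i<j}l_{ij}\,\Omega_{ij}.
\end{equation}
\end{itemize}

Let us call a pure class, or a braid representing it, {\em monomial} if for all even colours every eigenvalue of $\rho(\beta)$ is of the form $q^c=e^{ch}$ with $c\in\mathbb Q$. By (a) this does not depend on the choices made, and by (b) it is preserved when points are erased. By eq.(\ref{first}), the exponents $c$ occurring on a weight space are then the eigenvalues of $X$ on that space.

\begin{proposition}\label{kron}
Suppose that a pure class $\varphi$ is not monomial.

a) There are even colours for which $\varphi$ has infinite projective order on $W$ at every root of unity of sufficiently large order.

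b) For every compact simple simply connected group $G$ there is a colouring for which $\varphi$ has infinite projective order in the quantum $G$-representation at every sufficiently large level.
\end{proposition}

{\em Proof.} a) Choose $W$ on which some eigenvalue is not a power of $q$, and let $Q(q,z)$ be the characteristic polynomial of $\beta$ on $W$. It is the quotient of the characteristic polynomials on two consecutive weight spaces. Hence it is monic in $z$, has coefficients in $\mathbb Z[q^{\pm1}]$, has constant term $\pm q^a$, and specializes to the characteristic polynomial on conformal blocks.

Suppose that for all $|q|=1$ every root of $Q$ has modulus at most one. By Jensen's formula the logarithmic Mahler measure of $Q$ is zero. By the Kronecker theorem in several variables \cite{Boyd}, an integer Laurent polynomial with this property is, up to sign, a monomial times a product of cyclotomic polynomials evaluated at monomials. So each root of $Q$ equals $\zeta e^{ch}$ near $h=0$, with $c$ rational. By eq.(\ref{first}) we have $\zeta=1$, contrary to the choice of $W$.

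Thus $Q$ has a root of modulus greater than one for all $q$ in some open arc of the unit circle. Primitive roots of unity become equidistributed as their order grows. So every root of unity $q$ of large order has a Galois conjugate in this arc. If a power of the operator at $q$ were scalar, all its eigenvalues would be roots of unity, because its determinant is one. The same would then hold at the conjugate point, which is impossible.

b) Choose a simple root $\alpha$ with fundamental weight $\omega$, and give $p_i$ the colour $n_i\omega$ for $i\geq1$. In the corresponding tensor product consider the sum of the weight spaces of weights $\sum_{i\geq1} n_i\omega-m\alpha$, $m\geq0$. It is the module $V_{n_1}\otimes\cdots\otimes V_{n_k}$ over the subalgebra $U_{q_\alpha}(\mathfrak{sl}_2)$, and it is killed by the other positive root vectors. The $R$-matrices therefore act on it as those of $U_{q_\alpha}(\mathfrak{sl}_2)$, up to scalars, and its highest weight vectors are highest weight vectors for $G$. So at large level $W$ is a space of conformal blocks for $G$. The order of $q_\alpha$ tends to infinity with the level, and a) applies. $\Box$

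\medskip
It remains to prove that pseudo-Anosov classes are not monomial.

\section{Linking numbers of monomial braids}\label{lk}

In this section we use only the first order term of eq.(\ref{first}). Its eigenvalues must be rational, and this restricts the linking numbers severely.

\begin{proposition}\label{twin}
Let $\varphi$ be a monomial class and $k\geq3$. One can renumber the marked points, including the point at infinity, and choose a braid representing $\varphi$ so that
\begin{equation}\label{zero}
l_{1j}=0\qquad\mbox{for } j=2,\ldots,k.
\end{equation}
\end{proposition}

{\em Proof.} For positive colours, the weight space of depth one has a basis $v_1,\ldots,v_k$, where $v_i$ is obtained from the top vector by applying $F$ to the $i$-th factor. In this basis
$$
X=\sum_{i<j}l_{ij}n_in_j-2L,\qquad Lv_i=\sum_{j\neq i}l_{ij}(n_jv_i-n_iv_j).
$$
So $L$ has rational eigenvalues for all positive even colours, and the same is true for every subset of the strands. The vector $\sum v_i$ is killed by $L$. On the quotient by this vector, adding a constant to all the $l_{ij}$ changes $L$ by a rational scalar. We may therefore subtract a constant when testing rationality.

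{\em Three strands.} We claim that two of the numbers $l_{12},l_{13},l_{23}$ coincide. Otherwise we may assume that they are $a,b,0$ with $ab(a-b)\neq0$. On the quotient, $L$ has trace $(a+b)n_1+an_2+bn_3$ and determinant $abn_1(n_1+n_2+n_3)$. Its discriminant is
$$
\bigl(bn_3+(b-a)n_1+an_2\bigr)^2+4a(a-b)n_1n_2.
$$
For $n_1=n_2=2$ and large $n_3$ this is not a square, which is a contradiction.

{\em Four strands.} One cannot have $l_{12}=l_{23}=l_{34}=a$ and $l_{13}=l_{14}=l_{24}=b$ with $a\neq b$. Indeed, subtract $b$ and take all colours equal to $2$. Then $L$ is $2(a-b)$ times the Laplacian of a path with four vertices, which has the eigenvalues $2\pm\sqrt2$.

Now label the edges of the complete graph on $\{1,\ldots,k\}$ by the $l_{ij}$. Call a set $I$ of vertices a {\em module} if each vertex outside $I$ is joined to all of $I$ by edges with the same label. The whole vertex set is a module, and a module of the graph induced on a module is again a module. Let $I$ be minimal among the modules with at least two elements.

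No triangle carries three different labels. By Gallai's theorem \cite{Gal}, $I$ then has a partition into at least two modules such that at most two labels occur between different parts. By minimality the parts are single vertices, so at most two labels occur in $I$. The edges with one of these labels form a graph with no induced path on four vertices. Such a graph, or its complement, is disconnected \cite{Sei}. One of the components and the rest of $I$ are then both modules, so both are single vertices. Thus $I=\{i,j\}$, which means that
\begin{equation}\label{twins}
l_{im}=l_{jm}\qquad\mbox{for all } m\neq i,j.
\end{equation}

Put $l_{m0}=0$, so that eq.(\ref{twins}) holds for $m=0$ as well. For four distinct marked points, the number $l_{im}-l_{im'}-l_{jm}+l_{jm'}$ is the winding number of their cross-ratio along the braid. It does not depend on the point chosen as infinity, and by eq.(\ref{twins}) it vanishes. Now put $p_j$ at infinity. For the new linking numbers we get $l'_{im}=l'_{im'}$ for all $m,m'\neq i,j$. Multiplying the braid by a power of the full twist makes this common value zero. Finally, rename $p_i$ as $p_1$. $\Box$

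\section{Forks, noodles and laminations}\label{fn}

In this section we compare the algebraic information carried by a monomial braid with the way it moves arcs in the disc. We first recall two descriptions of the Lawrence--Krammer representation, which is a representation of the braid group over $\mathbb Q(x,t)$.

The first description is algebraic. Let $\mathcal V$ be the Verma module on whose top vector $q^H$ acts by an indeterminate $s$. Normalize the braiding so that it fixes the top vector of $\mathcal V\otimes\mathcal V$. Let $\hat\rho(\beta)$ be the matrix of a braid on the part of depth at most two of a tensor power of $\mathcal V$. Its entries lie in $\mathbb Z[s^{\pm1},q^{\pm1}]$. For a pure braid and $s=q^n$, $n\geq2$, it is conjugate to
\begin{equation}\label{norm}
q^{-n^2l}\rho(\beta),\qquad l=\sum_{i<j}l_{ij},
\end{equation}
acting on the part of depth at most two of the tensor power of $V_n$. By the theorem of Jackson and Kerler \cite{JK}, the highest weight vectors of depth two form the Lawrence--Krammer representation, with $x=s^2$ and $t=-q^{-2}$. Other conventions invert these variables, which makes no difference below.

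The second description is Bigelow's \cite{Big}. Fix two points $d_1,d_2$ on the boundary of a punctured disc. A {\em noodle} $N$ is an embedded arc from $d_1$ to $d_2$ avoiding the punctures. A {\em fork} $F$ is an embedded arc $T$ joining two punctures, called the {\em tine}, together with a handle joining $d_1$ to an interior point of $T$.

Suppose that $T$ crosses $N$ transversally at the points $z_i$. Let $\xi_i$ be the loop which goes from $d_1$ to $z_i$ along $F$ and returns along $N$. Let $a_i$ be the sum of its winding numbers around the punctures. Up to a monomial factor depending only on $N$, Bigelow's pairing is
\begin{equation}\label{pair}
\langle N,F\rangle=\sum_{i,j}\varepsilon_{ij}\,x^{a_i+a_j}\,t^{b_{ij}}.
\end{equation}
Here the signs $\varepsilon_{ij}$ and the integers $b_{ij}$ depend only on the positions of $N$ and $F$ in the disc, and not on the punctures away from them. We need two results of ref.~\cite{Big}.
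\begin{itemize}
\item[(B1)] The pairing is invariant under isotopy, and $\beta\mapsto\langle N,\beta F\rangle$ is a matrix coefficient of the Lawrence--Krammer representation. This is shown in the proof of the Basic Lemma there.
\item[(B2)] Suppose that $N$ and $T$ are in minimal position, that is, they bound no bigon free of punctures. Then the terms of eq.(\ref{pair}) for which $(a_i+a_j,b_{ij})$ is lexicographically maximal all have the same sign. This is the content of the proof of the Key Lemma there.
\end{itemize}
By (B2), in minimal position the highest power of $x$ in $\langle N,F\rangle$ is exactly $2\max a_i$. Reflecting the disc, we see that the lowest is exactly $2\min a_i$.

\medskip
In the next two propositions $\beta$ is a monomial pure braid on $k\geq3$ strands satisfying eq.(\ref{zero}). We denote by $\beta_M$ the braid obtained from $\beta$ by replacing the first strand by $M$ parallel, mutually unlinked copies.

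\begin{proposition}\label{ident}
There is a monic polynomial $\chi(z)$ with coefficients in $\mathbb Z[s^{\pm1},q^{\pm1}]$ such that $\chi(\hat\rho(\beta_M))=0$ for all $M\geq1$.
\end{proposition}

{\em Proof.} Let $\beta'$ be $\beta$ with the first strand erased, and let $\chi_0$ be the characteristic polynomial of $\hat\rho(\beta')$. Put
$$
\chi=\chi_0^{\,D},\qquad D=k(k+1)/2.
$$
The entries of $\chi(\hat\rho(\beta_M))$ are Laurent polynomials in $s$ and $q$. It is therefore enough to show that they vanish at $s=q^n$ for every even $n\geq2$.

By eq.(\ref{zero}), the braids $\beta'$, $\beta$ and $\beta_M$ have the same total linking number $l$. For the same reason the operator $X$ of $\beta$ is $1\otimes X'$, where $X'$ is the operator of $\beta'$. Let $\mathcal E$ be the set of eigenvalues of $X'$ on the part of depth at most two of $V_n^{\otimes(k-1)}$. Since $\beta'$ is monomial, the roots of $\chi_0$ at $s=q^n$ are the $q^{c-n^2l}$ with $c\in\mathcal E$.

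By property (c), the representation of $\beta_M$ on the part of depth at most two of $V_n^{\otimes(M+k-1)}$ is a direct sum of representations of $\beta$. Each summand is a weight space of depth at most two in some $V_{n'}\otimes V_n^{\otimes(k-1)}$ with $n'$ even, and has dimension at most $D$. The eigenvalues of $1\otimes X'$ on it belong to $\mathcal E$. Since $\beta$ is monomial, its eigenvalues there are of the form $q^c$ with $c\in\mathcal E$. After the normalization of eq.(\ref{norm}) they are roots of $\chi_0$. So $\chi_0^{\,D}$ annihilates every summand. $\Box$

\begin{proposition}\label{bound}
Let $N$ be a noodle, and let $F$ be a fork whose tine does not end at $p_1$. For $m\geq0$ put $\beta^mF$ in minimal position with respect to $N$. Then the winding numbers of the loops $\xi_i$ around $p_1$ are bounded independently of $i$ and $m$.
\end{proposition}

{\em Proof.} Fix $m$. Let $u_i$ be the winding number of $\xi_i$ around $p_1$, and let $w_i$ be the sum of its winding numbers around the other punctures. Introduce a new variable $y$ and put
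$$
P_m(y,x,t)=\sum_{i,j}\varepsilon_{ij}\,y^{u_i+u_j}\,x^{w_i+w_j}\,t^{b_{ij}}.
$$
Replace $p_1$ by $M$ punctures lying in a small disc which avoids $N$ and the fork. The same picture now represents $\beta_M^mF$, still in minimal position, and $a_i=Mu_i+w_i$. Hence
\begin{equation}\label{spec}
\langle N,\beta_M^mF\rangle=P_m(x^M,x,t).
\end{equation}

Write $\chi(z)=\sum_jc_jz^j$. By Proposition \ref{ident}, the theorem of Jackson and Kerler, and (B1), we have
$$
\sum_jc_j\,P_{m+j}(x^M,x,t)=0\qquad\mbox{for all } m\geq0 \mbox{ and } M\geq1,
$$
where $x=s^2$ and $t=-q^{-2}$. A Laurent polynomial in $y$ over $\mathbb Q(s,q)$ which vanishes at all the points $y=x^M$ is zero. Therefore
$$
\sum_jc_j\,P_{m+j}(y,x,t)=0.
$$
This recursion is monic and its coefficients do not contain $y$. So every $P_m$ is a linear combination, over $\mathbb Q(s,q)$, of the $P_j$ with $0\leq j<\deg\chi$. The powers of $y$ occurring in $P_m$ are thus bounded independently of $m$.

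On the other hand, by (B2) the highest power of $x$ in eq.(\ref{spec}) is $2\max(Mu_i+w_i)$ for every $M$. Letting $M$ tend to infinity with $m$ fixed, we find that the highest power of $y$ in $P_m$ is $2\max u_i$. In the same way the lowest is $2\min u_i$. $\Box$

\medskip
We can now state and prove the main result.

\begin{theorem}\label{main}
Let $G$ be a compact simple simply connected Lie group, and let $\varphi$ be a mapping class of a sphere with marked points.

a) If $\varphi$ has a pseudo-Anosov piece, there is a colouring of the marked points for which $\varphi$ has infinite projective order in the quantum $G$-representation at every sufficiently large level.

b) Otherwise $\varphi$ has finite projective order for all levels and all colourings.
\end{theorem}

{\em Remark 1.} For $G=SU(2)$ the proof gives even colours and applies to every root of unity of large order. The theorem therefore holds for the $SO(3)$ representations as well.

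{\em Remark 2.} For $G=SU(2)$ the conclusion extends to some classes on surfaces of any genus, including closed ones. Suppose that $\varphi$ has a pseudo-Anosov piece $P$ of genus zero, and that each component of the complement of $P$ has positive genus or contains a marked point. Give the boundary curves and marked points of $P$ the even colours provided by the theorem. At large level these extend to a colouring of the complement with a nonzero space of blocks. By factorization, the representation of a power of $\varphi$ then contains a summand which has the representation attached to $P$ as a tensor factor. So $\varphi$ has infinite order at all large levels.

\medskip
{\em Proof of the theorem.} In case b) a power of $\varphi$ is a product of commuting Dehn twists, each of which has finite order.

In case a), pass to a pure power of $\varphi$ which preserves a pseudo-Anosov piece and each of its boundary curves. Every disc complementary to this piece contains marked points. Keep one of them in each disc and give the others the colour $0$. We are reduced to a pure pseudo-Anosov class $\varphi$, and then $k\geq3$. By Proposition \ref{kron} it suffices to show that $\varphi$ is not monomial. Suppose that it is, and choose $\beta$ as in Proposition \ref{twin}.

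Give the punctured sphere a complete hyperbolic metric of finite area. Let $A$ be a simple geodesic from the cusp $p_0$ to the cusp $p_1$. Let $N$ be the geodesic from $p_0$ to itself which bounds a once-punctured disc containing $A$. Let $T$ be a simple geodesic from $p_2$ to $p_3$, and let $T_m$ be the geodesic isotopic to $\varphi^m(T)$. After a small neighbourhood of $p_0$ is removed, $N$ is a noodle and $T$ is the tine of a fork. Being geodesics, $N$ and $T_m$ are in minimal position.

Consider the infinite cyclic cover defined by the winding number around $p_1$. The lifts of $A$ cut it into sheets indexed by $\mathbb Z$. The geodesic $T_m$ meets $A$ only inside the punctured disc bounded by $N$, and exactly once on each passage through that disc. Since $N$ does not cross $A$, the index of the sheet changes by $\pm(u_j-u_i)$ along a lift of $T_m$ between $z_i$ and $z_j$. By Proposition \ref{bound} there is therefore a number $B$ such that, for every $m\geq0$, a lift of $T_m$ lies in $B$ consecutive sheets.

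Let $\gamma$ be the boundary of a regular neighbourhood of $T$, and let $\gamma_m$ be the closed geodesic isotopic to $\varphi^m(\gamma)$. The curve $\varphi^m(\gamma)$ is isotopic to the boundary of a thin neighbourhood of $T_m$, so it has a closed lift in $B$ consecutive sheets. The union of these sheets has geodesic boundary. Hence it contains a lift of $\gamma_m$ as well.

Let $\Lambda$ be the attracting geodesic lamination of $\varphi$. We use three standard facts (see, e.g., ref.~\cite{CB}). The lamination $\Lambda$ is compact and minimal. It is contained in every Hausdorff limit of a subsequence of the $\gamma_m$. Its complementary region containing $p_1$ is a once-punctured ideal polygon.

By the second fact, every segment of a leaf of $\Lambda$ is a limit of segments of the $\gamma_m$. So a lifted leaf meets at most $B+2$ sheets, and its closure is compact. This closure contains a compact minimal lamination $\tilde\Lambda$, which projects onto $\Lambda$. The translates of $\tilde\Lambda$ under the deck group therefore cover the whole preimage of $\Lambda$. They are minimal, so any two of them are equal or disjoint. They are compact, so two disjoint ones are at positive distance from each other. It follows that asymptotic leaves lie in the same translate.

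A small loop around $p_1$ generates the deck group. Hence the preimage of the punctured polygon is a single ideal polygon with infinitely many sides, invariant under the deck group. Consecutive sides are asymptotic, so all the sides lie in one translate of $\tilde\Lambda$. But a compact set cannot contain all the translates of a leaf. This contradiction proves the theorem. $\Box$

\section*{Appendix. Surfaces of positive genus}

In positive genus we do not have a family of finite dimensional representations with a free parameter $q$ to work with. At prime levels, reduction modulo the prime can take its place.

Let $g\geq3$, let $p\geq5$ be a prime, and put $d=(p-1)/2$. For $0\leq c<d$ let $\rho_{p,c}$ be the $SO(3)$ quantum representation at level $p$ of the surface of genus $g$ with one point of colour $2c$. The case $c=0$ is that of the closed surface. Up to Galois conjugation, $\rho_{p,c}$ is a tensor factor of the $SU(2)$ representation at $q=e^{\pi i/p}$ \cite{BHMV}, so the results below apply to the latter too.

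We use the following theorem of Gilmer and Masbaum \cite{GM1,GM2}. The representation $\rho_{p,c}$ is realized by a central extension of the mapping class group acting on a free $\mathbb Z[\zeta_p]$-module, where $\zeta_p$ is a primitive $p$-th root of unity. Modulo $1-\zeta_p$, its composition factors depend only on the action on homology modulo $p$. They are restrictions to $Sp(2g,\mathbb F_p)$ of representations of the algebraic group $Sp(2g)$, whose characters add up to
\begin{equation}
\Theta_c(\lambda_1,\ldots,\lambda_g)=\sum_{0\leq a_1,\ldots,a_g<d}N^{\,c}_{a_1\ldots a_g}\prod_{i=1}^g\mathrm{ch}_{d-1-a_i}(\lambda_i). \tag{A1}
\end{equation}
Here $\mathrm{ch}_n(\lambda)=\lambda^n+\lambda^{n-2}+\cdots+\lambda^{-n}$, and $N^{\,c}_{a_1\ldots a_g}$ is the multiplicity of $V_{2c}$ in the fusion product of the $V_{2a_i}$. In ref.~\cite{GM2} the weights are listed as $(d-1-a_i-2b_i)_i$, indexed by colourings of a tree with loops. Summing over the $b_i$ gives eq.(A1).

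The sum can be evaluated. Put
$$
[2a+1]_z=z^{-a}+z^{1-a}+\cdots+z^a,\qquad x_i=\lambda_i+\lambda_i^{-1},\qquad y=z+z^{-1}.
$$
If $z$ is a primitive $p$-th root of unity, then $V_{2a}\mapsto[2a+1]_z$ is a character of the fusion ring. The sum $\sum_{a<d}[2a+1]_z\,\mathrm{ch}_{d-1-a}(\lambda_i)$ is the coefficient of $v^{d-1}$ in
$$
\frac{1+v}{(1-yv+v^2)(1-x_iv+v^2)}.
$$
By partial fractions this coefficient is $([p]_{\lambda_i}-[p]_z)/(x_i-y)$. Since $[p]_z=0$, we obtain
\begin{equation}
\sum_{0\leq c<d}\Theta_c(\lambda)\,[2c+1]_z=\prod_{i=1}^g\frac{[p]_{\lambda_i}}{x_i-y}. \tag{A2}
\end{equation}

Now let $\varphi$ be a mapping class. Denote by $\varphi_*$ its action on the first homology of the closed surface, and by $\theta_1^{\pm1},\ldots,\theta_g^{\pm1}$ the eigenvalues of $\varphi_*$. Fix a prime $\mathfrak p$ of $\overline{\mathbb Q}$ above $p$. Let $\mu_i$ be the root of unity of order prime to $p$ which is congruent to $\theta_i$ modulo $\mathfrak p$. We claim that
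\begin{equation}
\rho_{p,c}(\varphi)\ \mbox{has finite projective order}\quad\Longrightarrow\quad\Theta_c(\mu_1,\ldots,\mu_g)\in\mathbb Q. \tag{A3}
\end{equation}
Indeed, let $U$ be the matrix of a lift of $\varphi$ to the central extension. Its determinant is a root of unity, so $U$ has finite order. Let $U'$ be the part of $U$ of order prime to $p$. It is a power of $U$, so its trace lies in $\mathbb Q(\zeta_p)$. The trace is also a sum of roots of unity of order prime to $p$, and hence it is rational. These roots of unity are congruent modulo $\mathfrak p$ to the eigenvalues of $U$. By the theorem quoted above, their sum is $\Theta_c(\mu)$.

\begin{proposition}\label{marked}
Let $\varphi$ be a mapping class of a surface of genus $g\geq3$ with at least one marked point. Suppose that $\varphi_*$ has an eigenvalue off the unit circle. Then for every sufficiently large prime $p$ there is a colouring for which $\varphi$ has infinite projective order in the $SO(3)$ representation at level $p$.
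\end{proposition}

{\em Proof.} Pass to a pure power and give all points but one the colour $0$. Let $d>g$, and suppose that $\rho_{p,c}(\varphi)$ has finite order for every $c$. Substitute $\lambda=\mu$ in eq.(A2). The numerator $\prod_i[p]_{\mu_i}$ is nonzero, because the $\mu_i$ have order prime to $p$.

Let $\sigma$ be an automorphism of $\overline{\mathbb Q}$ fixing $\zeta_p$. By eq.(A3) it fixes the left-hand side of eq.(A2) for each primitive $p$-th root of unity $z$. So the polynomials $\prod_i(x_i-y)$ and $\prod_i(\sigma x_i-y)$ have the same ratio at $d$ different values of $y$. Since $d>g$, they coincide.

Such automorphisms $\sigma$ induce the whole Galois group of $\mathbb Q(\mu_1,\ldots,\mu_g)$. Hence each $\mu_i$ has degree at most $2g$ over $\mathbb Q$, and its order divides a number $e$ depending only on $g$. The characteristic polynomial of $\varphi_*^e$ is therefore congruent to $(z-1)^{2g}$ modulo $p$. By hypothesis it is not equal to $(z-1)^{2g}$, so this can happen for only finitely many $p$. $\Box$

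\medskip
On a closed surface only $c=0$ is available. Call $\varphi$ {\em generic} if the Galois group of the characteristic polynomial of $\varphi_*$ is the full group of signed permutations of the pairs $\theta_i^{\pm1}$, of order $2^gg!$. A long random word in the generators of the mapping class group is generic with probability tending to one \cite{JKZ}.

\begin{proposition}\label{closed}
Let $\varphi$ be a generic mapping class of a closed surface of genus $g\geq3$. Then $\rho_{p,0}(\varphi)$ has infinite projective order for all but finitely many of the primes $p$ whose Frobenius element is not $\pm1$. These primes have density $1-2^{1-g}/g!$.
\end{proposition}

{\em Proof.} The density is given by Chebotarev's theorem. The multiplicative relations among the $\theta_i$ form a sublattice of $\mathbb Z^g$ invariant under signed permutations, so it is zero or of finite index. In the second case the $\theta_i$ would be roots of unity and the Galois group would be abelian. So the $\theta_i$ are multiplicatively independent. In particular, for large $p$ the numbers $\mu_i^{\pm1}$ are all distinct.

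Multiply eq.(A2) by $2-y$ and sum over all $p$-th roots of unity $z$. The term $z=1$ contributes zero on both sides. We have
$$
\sum_z(2-y)[2c+1]_z=2p\,\delta_{c,0},\qquad
\sum_z\frac{2-x_i}{x_i-y}=-p\,\frac{\kappa(\lambda_i)}{\kappa(\lambda_i^p)},
$$
where $\kappa(\lambda)=(\lambda-1)/(\lambda+1)$. Expanding in partial fractions with respect to $y$, we get
\begin{equation}
\Theta_0(\lambda)=-\frac12\prod_i[p]_{\lambda_i}\cdot\sum_i\frac{\kappa(\lambda_i)}{\kappa(\lambda_i^p)}\prod_{j\neq i}\frac1{x_j-x_i}. \tag{A4}
\end{equation}

The Frobenius element is a signed permutation $w=(\pi,\epsilon)$, and $\mu_i^p=\mu_{\pi(i)}^{\epsilon_i}$. Since $[p]_\lambda^2=(\lambda^p+\lambda^{-p}-2)/(\lambda+\lambda^{-1}-2)$, it follows that $\prod_i[p]_{\mu_i}=\pm1$. Hence $\Theta_0(\mu)=\pm\frac12R_w(\mu)$, where
$$
R_w(\lambda)=\sum_i\epsilon_i\,\frac{\kappa(\lambda_i)}{\kappa(\lambda_{\pi(i)})}\prod_{j\neq i}\frac1{x_j-x_i}
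$$
is one of finitely many rational functions over $\mathbb Q$.

For $w\neq\pm1$ this function is not constant. If $\pi(i)\neq i$ for some $i$, it has a pole along $\lambda_{\pi(i)}=1$. If $\pi$ is the identity and $\epsilon_i\neq\epsilon_j$, it has a pole along $\lambda_i=\lambda_j$.

Suppose now that $w\neq\pm1$ and that $\rho_{p,0}(\varphi)$ has finite order. By eq.(A3), $R_w(\mu)$ is rational. Clearing denominators gives a nonzero Laurent polynomial with rational coefficients which vanishes at $\mu$, and whose monomials belong to a finite set independent of $p$.

By Mann's theorem \cite{Mann}, in a minimal vanishing sum of roots of unity with rational coefficients, the ratios of the roots have order bounded in terms of the number of summands. So $\prod_i\mu_i^{m_i}=1$ for a nonzero vector $(m_i)$ taken from a finite set independent of $p$. Then $\mathfrak p$ divides the nonzero algebraic integer $\prod_i\theta_i^{m_i}-1$. This is possible for only finitely many $p$. $\Box$

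\end{document}
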